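\documentclass[11pt]{article}

\title{Weak amenability and triviality for uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,latexsym}
\usepackage{theorem}

\theorembodyfont{\sl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\rd{{\rm d}}
\def\udisc{{\overline\Delta}}
\def\sskip{\vskip 0.3cm\noindent}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every compact plane set $X$, the uniform algebra $R(X)$ is
weakly amenable if and only if $R(X)=C(X)$. We also show that this
characterization fails in two variables: there is a compact, polynomially
convex set $K\subseteq\C^2$ such that $P(K)$ is weakly amenable but
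$P(K)\neq C(K)$. In particular, non-trivial, weakly amenable uniform algebras
exist. These results answer three questions of J.F. Feinstein.
\end{abstract}

\section{Introduction}

Following Bade, Curtis and Dales \cite{BCD}, we call a commutative Banach
algebra $A$ {\it weakly amenable} if every continuous derivation from $A$ into
a commutative Banach $A$-bimodule is zero. They proved that only derivations
into the dual module $A'$ need be considered. Amenability implies weak
amenability, and weak amenability rules out non-zero, bounded point
derivations.

A uniform algebra on a compact space $X$ is {\it trivial} if it is $C(X)$. By
a theorem of Sheinberg \cite[Theorem 5.6.2]{D}, the amenable uniform algebras
are exactly the trivial ones. On the other hand, Wermer \cite{W} found a
compact plane set $X$ for which $R(X)$ is non-trivial and has no non-zero,
bounded point derivations. S.E. Morris conjectured that the absence of such
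derivations makes $R(X)$ weakly amenable, and Feinstein \cite{F2} disproved
this by constructing a special Swiss cheese. Heath \cite{H} then obtained a
regular counterexample, and Izzo \cite{I} a strongly regular one. For general
$X$, Feinstein \cite{F1} had shown that a non-trivial $R(X)$ always has a
non-zero, continuous derivation into some complete, metrizable module.

Three questions were left open in \cite{F2}. Is $R(X)$ trivial whenever it is
weakly amenable? Does a non-trivial, weakly amenable uniform algebra exist?
Can differentiation give a non-zero, bounded derivation from $R_0(X)$ into an
$L^1$-space when $R(X)$ has no non-zero, bounded point derivations? The second
question was raised again in \cite[Question 5.1]{FH} and is recorded as open
in \cite{I}. We shall show that the answer to each of the three is yes.

For background on uniform algebras we refer to \cite{Browder} and
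\cite{Stout}.
\sskip
{\bf Notation.} We write $\Delta(a,r)$ for the open disc with centre $a$ and
radius $r$, $\udisc$ for the closed unit disc, and $m$ for area measure.
Measures are finite, complex Borel measures. The supremum of $|f|$ over a set
$E$ is $|f|_E$. If $X\subseteq\C$ is compact, $R_0(X)$ is the algebra of
rational functions with no poles on $X$, and $R(X)$ is its closure in $C(X)$.
If $K\subseteq\C^2$ is compact, $P(K)$ is the closure of the polynomials in
$C(K)$.

For a uniform algebra on $X$ and a point $x\in X$, $M_x$ is the ideal of
functions which are zero at $x$, and $J_x$ is the ideal of functions which are
zero near $x$. The algebra is {\it strongly regular} if $\overline{J_x}=M_x$
for every $x$.
\sskip
Our first theorem shows that no special construction is needed to produce
derivations on $R(X)$.

\begin{theorem}\label{plane}
Let $X$ be a compact plane set with $R(X)\neq C(X)$. Then there is a compact
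set $F\subseteq X$ of positive area such that, for each $p\in[1,\infty)$, there
is a constant $C_p$ with
$$\left(\int_F|f'|^p\,\rd m\right)^{1/p}\leq C_p|f|_X\qquad(f\in R_0(X)).$$
Consequently, for every compact plane set $X$, $R(X)$ is weakly amenable if and
only if $R(X)=C(X)$.
\end{theorem}

Thus {\it every} non-trivial $R(X)$ without non-zero, bounded point derivations
is a counterexample to Morris's conjecture. Applying the theorem to Wermer's
set, with $p=1$, settles the third question. The same set shows that the range
of $p$ is best possible: an estimate with $p=\infty$ would make
$f\mapsto f'(x)$ bounded for each $x$ in the closed support of $m|F$.

In view of Theorem \ref{plane} and Sheinberg's theorem, one might expect all
weakly amenable uniform algebras to be trivial. Our second theorem shows that
they are not.

\begin{theorem}\label{example}
There is a compact, polynomially convex set $K\subseteq\C^2$ such that $P(K)$
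is weakly amenable and $P(K)\neq C(K)$. Moreover, $P(K)$ is strongly regular
and every point of $K$ is a peak point for $P(K)$.
\end{theorem}

Since $K$ is polynomially convex, $P(K)$ is also the closure of the rational
functions with poles off $K$. By Theorem \ref{plane}, the dimension cannot be
lowered, for either polynomial or rational approximation.

The example is obtained from $R(X)$, for a suitable Swiss cheese $X$, by
adjoining roots of the functions $z-\lambda$ ($\lambda\notin X$), using the
method of Cole \cite{C}. The roots force the logarithmic derivative of an
invertible function $u$ to be controlled by $\log|u|$. We choose $X$ so that no
non-zero derivation on $R(X)$ satisfies this extra estimate.

\section{Construction of the derivations}

To prove Theorem \ref{plane} we express $f'$ as a singular integral against an
annihilating measure. Such integrals satisfy weak-type estimates, and the
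principle that one can pass from these to norm estimates by discarding a small
set is familiar from Nikishin's work \cite{N}. Here we find the set directly,
using the Calder\'on--Zygmund decomposition and the Marcinkiewicz integral (see
\cite[Chapters I and II]{Stein}). We need the following case of the
Calder\'on--Zygmund theorem \cite[Chapter II]{Stein}.

\begin{proposition}\label{CZ}
Let $1<p<\infty$. For $g\in L^p(\C)$ the limit
$$Tg(z)=\lim_{\varepsilon\to0}\int_{|\zeta-z|>\varepsilon}
\frac{g(\zeta)}{(\zeta-z)^2}\,\rd m(\zeta)$$
exists for almost every $z$, and $T$ is a bounded operator on $L^p(\C)$.
\end{proposition}

For the rest of this section, suppose that $R(X)\neq C(X)$, and fix a non-zero
measure $\nu$ on $X$ which annihilates $R(X)$. Recall that the Cauchy transform
$$\widehat\nu(z)=\int\frac{\rd\nu(\zeta)}{\zeta-z}$$
converges absolutely almost everywhere, and that the set $Z$ on which it
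converges absolutely to a non-zero value has positive area. As $\nu$
annihilates $R(X)$, we have $Z\subseteq X$. Fix $t>9\|\nu\|/m(Z)$.

Let $Q_1,Q_2,\dots$ be the maximal half-open dyadic squares $Q$ satisfying
$|\nu|(Q)>t\,m(Q)$. (The list may be finite or empty.) These squares are
disjoint, and
$$\sum_j m(Q_j)\leq\|\nu\|/t,\qquad |\nu|(Q_j)\leq4t\,m(Q_j),$$
the latter by maximality. Set $E=\C\setminus\bigcup_jQ_j$. Every dyadic square
$Q$ which meets $E$ has $|\nu|(Q)\leq t\,m(Q)$. Covering a Borel subset of $E$
by disjoint squares of this kind inside any open set containing it, we see
that $|\nu|\leq t\,m$ on $E$.

For $f\in C(X)$, let $g_f$ be the function which on $E$ is the density of
$f\nu$ with respect to $m$, and which on $Q_j$ takes the constant value
$m(Q_j)^{-1}\int_{Q_j}f\,\rd\nu$. The map $f\mapsto g_f$ is linear, with
$\|g_f\|_\infty\leq4t|f|_X$ and $\|g_f\|_1\leq\|\nu\|\,|f|_X$. Hence
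\begin{equation}\label{gp}
\|g_f\|_p\leq\max\{4t,\|\nu\|\}\,|f|_X\qquad(1\leq p\leq\infty).
\end{equation}

Let $Q_j$ have centre $c_j$ and side $d_j$, and let $Q_j^*$ be the concentric
square of side $3d_j$. Set
$$G=Z\setminus\bigcup_jQ_j^*,\qquad
J(z)=\sum_j\frac{d_j|\nu|(Q_j)}{|z-c_j|^3}\quad(z\in G).$$
Our choice of $t$ gives $m(G)>0$. Integrating term by term gives
$\int_GJ\,\rd m\leq2\pi\|\nu\|$, so $J$ is finite almost everywhere on $G$.
Note that neither $G$ nor $J$ depends on $f$.

\begin{lemma}\label{pointwise}
There is an absolute constant $C_0$ such that, for each $f\in R_0(X)$ and
almost every $z\in G$,
$$|f'(z)\widehat\nu(z)|\leq|Tg_f(z)|+|f|_X\bigl(|Tg_1(z)|+C_0J(z)\bigr).$$
\end{lemma}
\Proof
Fix $z\in G$ at which $Tg_f$ and $Tg_1$ exist, and set $\phi=f-f(z)$. The
function $\zeta\mapsto(\phi(\zeta)-f'(z)(\zeta-z))/(\zeta-z)^2$ is in $R_0(X)$,
so
\begin{equation}\label{formula}
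f'(z)\widehat\nu(z)=\int\frac{\phi(\zeta)}{(\zeta-z)^2}\,\rd\nu(\zeta).
\end{equation}
This integral converges absolutely, because $z\in Z$ and there is a constant
$L$ with $|\phi(\zeta)|\leq L|\zeta-z|$ on $X$.

Since $z\notin Q_j^*$, we have $|\zeta'-z|\leq3|\zeta-z|$ for all
$\zeta,\zeta'\in Q_j$. It follows that $|g_\phi(\zeta)|\leq12tL|\zeta-z|$ for
almost all $\zeta\in\C$. As $g_\phi=g_f-f(z)g_1$ is also integrable, we obtain
\begin{equation}\label{good}
\int\frac{g_\phi(\zeta)}{(\zeta-z)^2}\,\rd m(\zeta)=Tg_f(z)-f(z)Tg_1(z),
\end{equation}
with the integral again converging absolutely.

The measure $\beta=\phi\nu-g_\phi m$ is zero on $E$, and satisfies
$\beta(Q_j)=0$ and $|\beta|(Q_j)\leq4|f|_X|\nu|(Q_j)$. Thus the integrals in
(\ref{formula}) and (\ref{good}) differ by
$$\sum_j\int_{Q_j}\left(\frac1{(\zeta-z)^2}-\frac1{(c_j-z)^2}\right)
\rd\beta(\zeta).$$
The derivative of $(\zeta-z)^{-2}$ has modulus at most $54|z-c_j|^{-3}$ on
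$Q_j$, so the $j$th integrand has modulus at most $54d_j|z-c_j|^{-3}$. The
result follows, with $C_0=216$.
\QED

\noindent{\bf Proof of Theorem \ref{plane}.}
The functions $1/|\widehat\nu|$, $J$ and $|Tg_1|$ are finite almost everywhere
on $G$. We may therefore choose a compact set $F\subseteq G$ of positive area
on which all three are bounded. By Lemma \ref{pointwise} there is a constant
$C$ such that, for each $f\in R_0(X)$,
$$|f'|\leq C\bigl(|Tg_f|+|f|_X\bigr)\quad\hbox{almost everywhere on }F.$$
For $1<p<\infty$, the required estimate now follows from Proposition \ref{CZ}
and (\ref{gp}). The case $p=1$ follows by H\"older's inequality.

Under pointwise multiplication, $L^p(F,m)$ is a commutative Banach
$R(X)$-bimodule. The map $f\mapsto f'|F$ extends to a continuous derivation
from $R(X)$ into this module, and it sends $z$ to $1$. So $R(X)$ is not weakly
amenable. Conversely, $C(X)$ is amenable, and hence weakly amenable.
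\QED

\section{Construction of the Swiss cheese}

We now turn to Theorem \ref{example}. As in Wermer's example \cite{W}, we
delete small discs centred on a sequence of increasingly fine grids.

Let $S$ be the square $\{x+iy:|x|\leq1,\ |y|\leq1\}$. For $n\in\N$ set
$$\rho_n=2^{-n^3},\qquad\delta_n=\frac1{16n^2},\qquad r_n=\delta_n\rho_n^2.$$
Divide $S$ into $4/\rho_n^2$ closed squares of side $\rho_n$, and let
$\Gamma_n$ be the set of their centres. The radii of all the discs
$\Delta(a,r_n)$ ($n\in\N$, $a\in\Gamma_n$) add up to $\pi^2/24<1/2$.

By \cite[Theorem 1.2]{I}, we may delete from $\udisc$ a sequence of open discs,
with radii adding up to less than $1/2$, so as to leave a set $X_1$ for which
$R(X_1)$ is strongly regular. (This is used only to make the final example
strongly regular. For all its other properties one may take $X_1=\udisc$.)
From now on,
$$X=X_1\setminus\bigcup_{n\in\N}\ \bigcup_{a\in\Gamma_n}\Delta(a,r_n).$$
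Clearly $X$ has empty interior. Also $R(X)\neq C(X)$, because $X$ is obtained
from $\udisc$ by deleting open discs whose radii have sum less than $1$
\cite[Lemma 24.1]{Stout}.
\sskip
{\bf Notation.} When $n$ is understood we write $\rho,\delta,r$ for
$\rho_n,\delta_n,r_n$. For $z\in S$, we choose one of the squares of side
$\rho$ containing $z$ and call its centre $a(z)$. The symbol $\sum'$ denotes a
sum over $a\in\Gamma_n\setminus\{a(z)\}$.

\begin{lemma}\label{sums}
For $z\in S$ and $\eta>0$,
\begin{equation}\label{rings}
\sideset{}{'}\sum_{|z-a|\leq\eta}\frac{\rho^2}{|z-a|}\leq32\eta,\qquad
\sideset{}{'}\sum\frac{\rho^2}{|z-a|^2}\leq32\bigl(1+\log(2/\rho)\bigr).
\end{equation}
For each $\phi\in C(S)$ we have, uniformly for $z\in S$,
\begin{equation}\label{riemann}
\lim_{n\to\infty}\ \rho^2\sideset{}{'}\sum\frac{\phi(a)}{z-a}
=\int_S\frac{\phi(\zeta)}{z-\zeta}\,\rd m(\zeta).
\end{equation}
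\end{lemma}
\Proof
Group the centres according to their distance $j\rho$ from $a(z)$ in the
maximum norm, where $1\leq j\leq2/\rho$. The $j$th group has at most $8j$
members, each satisfying $|z-a|\geq j\rho/2$. Summing over $j$ gives
(\ref{rings}).

Given $\eta>0$, take a continuous function $\chi:[0,\infty)\to[0,1]$ which is
$0$ on $[0,\eta/2]$ and $1$ on $[\eta,\infty)$. Replacing the kernel
$1/(z-\zeta)$ by $\chi(|z-\zeta|)/(z-\zeta)$ changes the sum in
(\ref{riemann}) by at most $32\eta|\phi|_S$, and the integral by at most
$2\pi\eta|\phi|_S$. The new kernel is continuous on $S\times S$, and it
vanishes at $\zeta=a(z)$ once $\rho<\eta/2$. So the new sums are Riemann sums
which converge uniformly to the new integral. As $\eta$ was arbitrary,
(\ref{riemann}) follows.
\QED

The next two lemmas are the properties of $X$ on which the example rests.

\begin{lemma}\label{dense}
If $k\in L^{3/2}(X,m)$ and $\int_Xfk\,\rd m=0$ for all $f\in R_0(X)$, then
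$k=0$ almost everywhere.
\end{lemma}
\Proof
Let $\psi$ be a smooth function with compact support in the interior of $S$,
and set $\phi=\pi^{-1}\bar\partial\psi$. By the Cauchy--Green formula, the
right-hand side of (\ref{riemann}) is $\psi(z)$. The functions
$$f_n(z)=\rho^2\sum_{a\in\Gamma_n}\frac{\phi(a)}{z-a}$$
belong to $R_0(X)$. Since $|z-a|\geq r$ for $z\in X$ and $a\in\Gamma_n$,
$$\int_X\left|\frac{\rho^2}{z-a(z)}\right|^3\rd m(z)
\leq\frac4{\rho^2}\cdot\rho^6\cdot\frac{2\pi}r=\frac{8\pi\rho^2}\delta\to0.$$
Together with (\ref{riemann}), this shows that $f_n\to\psi$ in $L^3(X,m)$.
Hence $\int_X\psi k\,\rd m=0$ for every such $\psi$, and the result follows.
\QED

For a measure $\sigma$ on $X$ we define, almost everywhere on $\C$,
$$U_\sigma(\lambda)=\int\log|\lambda-\zeta|\,\rd\sigma(\zeta),\qquad
w_\sigma(\lambda)=\frac12\int\frac{\rd\sigma(\zeta)}{\bar\lambda-\bar\zeta}.$$
Both functions are smooth off $X$. By Minkowski's inequality, $w_\sigma$ is
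locally in $L^{3/2}$. In the sense of distributions,
\begin{equation}\label{dist}
\bar\partial U_\sigma=w_\sigma,\qquad\partial w_\sigma=\frac\pi2\,\sigma.
\end{equation}

\begin{lemma}\label{mean}
Let $\sigma$ be a measure on $X$ such that $w=w_\sigma$ vanishes off $X$.
Suppose that there is a constant $C$ with
$$\int_X|h'w|\,\rd m\leq C|h|_X\qquad(h\in R_0(X)).$$
Then $\int_Xw\,\rd m=0$.
\end{lemma}
\Proof
Set $h_n(z)=r\sum_{a\in\Gamma_n}1/(z-a)$. Then $h_n\in R_0(X)$, and
(\ref{rings}) with $\eta=3$ gives $|h_n|_X\leq1+96\delta\leq7$.

We consider only $n$ so large that $\rho^{5/4}<\rho/2$. The annulus
$$A_a=\{z:\rho^{7/4}\leq|z-a|\leq\rho^{5/4}\}$$
then lies inside the square with centre $a\in\Gamma_n$. For $z\in A_a$, the
term of $h_n'(z)$ corresponding to $a$ has modulus
$r|z-a|^{-2}\geq\delta\rho^{-1/2}$. By (\ref{rings}), the other terms
contribute at most $32\delta(1+\log(2/\rho))$. Thus, for large $n$,
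\begin{equation}\label{lower}
|h_n'(z)|\geq\frac r{2|z-a|^2}\qquad(z\in A_a,\ a\in\Gamma_n).
\end{equation}
Let $L_n=\int_{A_a}|z-a|^{-2}\,\rd m=\pi\log(1/\rho)$. Define $\theta_n$ to be
$\rho^2L_n^{-1}|z-a|^{-2}$ on each $A_a$, and $0$ elsewhere. By (\ref{lower}),
\begin{equation}\label{blowup}
7C\geq\int_X|h_n'w|\,\rd m\geq
\frac{\delta_nL_n}2\left|\int w\,\theta_n\,\rd m\right|.
\end{equation}
Since $\delta_nL_n=(\pi n\log2)/16\to\infty$, it remains only to prove that
$\int w\,\theta_n\,\rd m\to\int_Sw\,\rd m$.

The mean value of $1/(z-\zeta)$ over the circle $|\zeta-a|=s$ is $1/(z-a)$ if
$s<|z-a|$, and is $0$ if $s>|z-a|$. On $A_a$, the function $\theta_n$ is radial
about $a$ and has integral $\rho^2$. So, for $z\in S$,
$$\left|\int\frac{\theta_n(\zeta)}{z-\zeta}\,\rd m(\zeta)
-\rho^2\sideset{}{'}\sum\frac1{z-a}\right|
\leq\frac{\rho^2}{\rho^{7/4}}=\rho^{1/4},$$
the only discrepancy coming from $A_{a(z)}$. By (\ref{riemann}),
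$$\int\frac{\theta_n(\zeta)}{z-\zeta}\,\rd m(\zeta)\to
\int_S\frac{\rd m(\zeta)}{z-\zeta}\quad\hbox{uniformly for }z\in S.$$
Taking complex conjugates, integrating with respect to $\sigma$ and applying
Fubini's theorem, we obtain the required limit.
\QED

We apply these lemmas to logarithmic potentials.

\begin{lemma}\label{potential}
Let $\sigma$ be a measure on $X$ such that $U_\sigma$ is holomorphic off $X$
and tends to $0$ at infinity. Then $w_\sigma$ vanishes off $X$, and
$$U_\sigma(\lambda)=-\frac1\pi\int_X\frac{w_\sigma(z)}{z-\lambda}\,\rd m(z)
\qquad(\lambda\notin X).$$
\end{lemma}
\Proof
The first assertion is immediate from (\ref{dist}). Regarded as locally
integrable functions on $\C$, the two sides of the formula both have
$\bar\partial$-derivative $w_\sigma$. By Weyl's lemma their difference agrees
almost everywhere with an entire function. This function tends to $0$ at
infinity, so it is zero. Finally, both sides are continuous off $X$.
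\QED

Recall that the functions $1/(z-\lambda)$, $\lambda\notin X$, span a dense
subspace of $R(X)$.

\begin{lemma}\label{logs}
The real linear span of the functions $\log|z-\lambda|$, $\lambda\notin X$, is
dense in $C_\R(X)$.
\end{lemma}
\Proof
If a measure $\sigma$ on $X$ annihilates these functions, then $U_\sigma=0$ off
$X$. By Lemma \ref{potential}, $w_\sigma$ vanishes off $X$ and $w_\sigma m$
annihilates $R(X)$. Lemma \ref{dense} gives $w_\sigma=0$, and so $\sigma=0$ by
(\ref{dist}).
\QED

The following result is the means by which we shall eliminate derivations.

\begin{proposition}\label{key}
Let $\Lambda\in R(X)'$. Suppose that there is a constant $C$ such that
\begin{equation}\label{logest}
\left|\sum_{j=1}^Nc_j\,\Lambda\!\left(\frac h{z-\lambda_j}\right)\right|
\leq C\,|h|_X\,\Biggl|\sum_{j=1}^Nc_j\log|z-\lambda_j|\Biggr|_X
\end{equation}
whenever $h\in R_0(X)$, $N\in\N$, $c_j\in\R$ and $\lambda_j\in\C\setminus X$.
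Then $\Lambda(1)=0$.
\end{proposition}
\Proof
Let $h\in R_0(X)$. By (\ref{logest}) and the Hahn--Banach theorem, applied to
real and imaginary parts separately, there is a measure $\sigma_h$ on $X$ with
$\|\sigma_h\|\leq2C|h|_X$ and
$$U_{\sigma_h}(\lambda)=\Lambda\!\left(\frac h{z-\lambda}\right)
\qquad(\lambda\notin X).$$
The right-hand side is holomorphic in $\lambda$ and tends to $0$ at infinity.
Write $w_h$ for $w_{\sigma_h}$. By Lemma \ref{potential}, $w_h$ vanishes off
$X$, and
\begin{equation}\label{rep}
\Lambda(hf)=-\frac1\pi\int_Xfw_h\,\rd m
\end{equation}
for $f=1/(z-\lambda)$, and hence for all $f\in R(X)$.

Using (\ref{rep}) for the pairs $(h,f)$ and $(1,hf)$, we see that
$(w_h-hw_1)m$ annihilates $R(X)$. By Lemma \ref{dense}, $w_h=hw_1$ almost
everywhere. We apply $\partial$ to this identity on a neighbourhood of $X$
where $h$ is holomorphic. By (\ref{dist}),
$$h'w_1m=\frac\pi2\,(\sigma_h-h\sigma_1).$$
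Therefore $\int_X|h'w_1|\,\rd m\leq2\pi C|h|_X$ for all $h\in R_0(X)$. Lemma
\ref{mean} now gives $\int_Xw_1\,\rd m=0$, and so $\Lambda(1)=0$ by
(\ref{rep}).
\QED

\section{Weak amenability without triviality}

In this section we form a Cole extension $B$ of $R(X)$, with $X$ as in Section
3, and show that it has all the properties listed in Theorem \ref{example}.

Fix a sequence $(\lambda_j)$ which is dense in $\C\setminus X$. Let $Y$ be the
set of all points $(z,(t_{j,k})_{j,k\in\N})$ of $X\times\C^{\N\times\N}$
satisfying
$$t_{j,1}^2=z-\lambda_j,\qquad t_{j,k+1}^2=t_{j,k}\qquad(j,k\in\N).$$
Then $Y$ is compact and metrizable, and the projection $\Pi:Y\to X$ is
surjective. We regard $z$ and the $t_{j,k}$ as functions on $Y$, and we
identify each $f\in C(X)$ with $f\circ\Pi$. Let $B_n$ be the algebra of
polynomials in $t_{1,n},\dots,t_{n,n}$ with coefficients in $R_0(X)$. These
algebras increase with $n$, and the closure $B$ of their union is a uniform
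algebra on $Y$. Each $t_{j,k}$ is invertible in $B$, since its $2^k$th power is
$z-\lambda_j$.

The map $(z,t_{1,n},\dots,t_{n,n})$ takes $Y$ onto
$$Y_n=\{(z,s_1,\dots,s_n):z\in X,\ s_j^{2^n}=z-\lambda_j\ (1\leq j\leq n)\},$$
so we may also view $B_n$, isometrically, as an algebra of functions on $Y_n$.
Let $G_n$ be the finite group which acts on $Y_n$ by multiplying the
coordinates $s_j$ independently by $2^n$th roots of unity. This action is free,
its orbits are the fibres over the points of $X$, and it preserves $B_n$. The
average over $G_n$ of a monomial in the $s_j$ is either $0$ or a polynomial in
$z$. Hence averaging maps $B_n$ into $R_0(X)$, and in particular
\begin{equation}\label{invariant}
\hbox{every $G_n$-invariant element of $B_n$ is in $R_0(X)$.}
\end{equation}

The first lemma records standard features of Cole's construction.

\begin{lemma}\label{basic}
The maximal ideal space of $B$ is $Y$, and $B\neq C(Y)$.
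\end{lemma}
\Proof
A character $\chi$ on $B$ restricts on $R(X)$ to evaluation at some $x\in X$.
The point $(x,(\chi(t_{j,k})))$ satisfies the equations defining $Y$.
Evaluation at this point agrees with $\chi$ on each $B_n$, and hence on $B$.

If $f\in C(X)$ and $b\in B_n$, the average of $b$ over $G_n$ is an element of
$R_0(X)$ within $|f-b|_Y$ of $f$. So $B\cap C(X)=R(X)\neq C(X)$.
\QED

\begin{lemma}\label{wa}
The algebra $B$ is weakly amenable.
\end{lemma}
\Proof
Let $D:B\to B'$ be a continuous derivation. Fix $b\in B$, and define
$\Lambda\in R(X)'$ by $\Lambda(f)=D(z)(fb)$. We shall verify (\ref{logest}).

The map $u\mapsto u^{-1}\cdot D(u)$ is a homomorphism from the group of
invertible elements of $B$ into the additive group $B'$. In particular,
\begin{equation}\label{roots}
t_{j,k}^{-1}\cdot D(t_{j,k})=2^{-k}(z-\lambda_j)^{-1}\cdot D(z).
\end{equation}
Let $c_1,\dots,c_N$ be dyadic rationals, say $c_j=2^{-k}p_j$ with integers
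$p_j$. Set
$$u=\prod_{j=1}^Nt_{j,k}^{p_j},\qquad
\phi=\log|u|=\sum_{j=1}^Nc_j\log|z-\lambda_j|.$$
For $h\in R_0(X)$, (\ref{roots}) gives
$$\left|\sum_{j=1}^Nc_j\,\Lambda\!\left(\frac h{z-\lambda_j}\right)\right|
=|D(u)(u^{-1}hb)|\leq\|D\|\,|b|_Y|h|_X\exp(2|\phi|_X).$$
By continuity, the inequality between the outer terms holds for arbitrary real
$c_j$, and with arbitrary points of $\C\setminus X$ in place of the
$\lambda_j$. Now replace each $c_j$ by $sc_j$, where $s>0$, and divide by $s$.
Since
$$\inf_{s>0}s^{-1}\exp(2s|\phi|_X)=2e|\phi|_X,$$
we obtain (\ref{logest}) with $C=2e\|D\|\,|b|_Y$.

By Proposition \ref{key}, $D(z)(b)=\Lambda(1)=0$. As $b$ was arbitrary,
$D(z)=0$. Therefore $D$ vanishes on $R_0(X)$ and, by (\ref{roots}), at every
$t_{j,k}$. These functions generate $B$, so $D=0$.
\QED

Lemmas \ref{basic} and \ref{wa} already give a non-trivial, weakly amenable
uniform algebra. For its remaining properties we need a local description of
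$B_n$.

Let $W$ be an open disc centred at a point of $X$ and containing none of
$\lambda_1,\dots,\lambda_n$. Each choice of holomorphic $2^n$th roots $\beta_j$
of $z-\lambda_j$ on $W$ determines a {\it sheet}
$$\Sigma=\{y\in\Pi^{-1}(W):t_{j,n}(y)=\beta_j(\Pi(y))\ (1\leq j\leq n)\}.$$
The sheets form a finite partition of $\Pi^{-1}(W)$ into open sets, and on
$\Pi^{-1}(W)$ the indicator function of $\Sigma$ is
\begin{equation}\label{sheet}
\chi_\Sigma=\prod_{j=1}^n\Biggl(2^{-n}\sum_{i=0}^{2^n-1}
\bigl(t_{j,n}/\beta_j(z)\bigr)^i\Biggr).
\end{equation}
If $b\in B_n$ and $W$ is small enough to avoid the poles of its coefficients,
then on each sheet $b$ agrees with a holomorphic function of $z\in W$.

\begin{lemma}\label{peak}
Every point of $Y$ is a peak point for $B$, and $B$ is strongly regular.
\end{lemma}
\Proof
Let $y\in Y$ and $x=\Pi(y)$. Since $Y$ is metrizable, $y$ is a peak point
provided that its only representing measure is the point mass. Let $\tau$ be a
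representing measure for $y$. For $u$ and $\phi$ as in the proof of Lemma
\ref{wa}, the inequality $|u(y)|\leq\int|u|\,\rd\tau$ reads
$$e^{\phi(x)}\leq\int e^\phi\,\rd\tau.$$
By Lemma \ref{logs} this extends to all $\phi\in C_\R(X)$. Taking
$\phi=-s|z-x|$ and letting $s\to\infty$ shows that $\tau$ is concentrated on
$\Pi^{-1}(x)$. On this fibre $t_{j,k}$ has constant modulus $|t_{j,k}(y)|$, and
its integral is $t_{j,k}(y)$. Hence $t_{j,k}=t_{j,k}(y)$ almost everywhere with
respect to $\tau$, for all $j$ and $k$. So $\tau$ is the point mass at $y$.

For strong regularity, it suffices to prove that each $b\in B_n$ with $b(y)=0$
lies in $\overline{J_y}$. Choose a disc $W$ centred at $x$ such that
$b=(z-x)\gamma(z)$ on the sheet $\Sigma$ containing $y$, with $\gamma$
holomorphic on $W$. Strongly regular uniform algebras are normal \cite{Wilken}.
Thus, by restriction from $X_1$, there is $f\in R(X)$ which is $1$ near $x$ and
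$0$ outside a compact subset of $W$.

Approximation by Taylor polynomials shows that the product of $f$ with any
function holomorphic on $W$, extended by zero, is in $R(X)$. So, by
(\ref{sheet}), both $f\chi_\Sigma$ and $f\gamma\chi_\Sigma$ are in $B$. Now
$$b=b\,(1-f\chi_\Sigma)+(z-x)f\gamma\chi_\Sigma.$$
The first term is in $J_y$. The second is in $\overline{J_y}$, because the
strong regularity of $R(X_1)$ gives $z-x\in\overline{J_y}$.
\QED

It remains to reduce the number of generators to two. It is classical that
$R(X)$ is doubly generated \cite[Corollary 24.4]{Stout}, and Cole, Ghosh and
Izzo \cite{CGI} obtained a doubly generated counterexample to the peak point
conjecture. The argument below combines the classical idea of encoding poles in
a small perturbation with that of the primitive element theorem.

\begin{lemma}\label{primitive}
Let $b,v_0\in B_n$. Then there are functions $v\in B_n$, arbitrarily close to
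$v_0$, such that $b$ is a polynomial in $z$ and $v$.
\end{lemma}
\Proof
We work on $Y_n$, and begin with two observations. First, if $f\in B_n$ has no
zeros then $1/f\in B_n$, because $\prod_{g\in G_n}f\circ g$ is an invertible
element of $R_0(X)$ by (\ref{invariant}). Secondly, every $f\in B_n$ has
nowhere dense range. Indeed, the range is compact, and it is a finite union of
images under holomorphic functions of sets $X\cap W$. Each such image is
meagre, since $X$ is nowhere dense and a non-constant holomorphic function is a
local homeomorphism off a discrete set.

For $g\in G_n\setminus\{1\}$, let $O_g$ be the set of $f\in B_n$ such that
$f-f\circ g$ has no zeros. This set is open in $B_n$, and it contains some
coordinate $s_j$. For any $f\in B_n$, we have $f+\varepsilon s_j\in O_g$ unless
$\varepsilon$ is in the range of $-(f-f\circ g)/(s_j-s_j\circ g)$. By our two
observations this range is nowhere dense, so $O_g$ is dense in $B_n$. As $G_n$
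is finite, we may choose $v_1$, as close as we wish to $v_0$, which belongs to
every $O_g$.

Consider the following polynomials in an indeterminate $\xi$, where $g$ and
$g'$ range over $G_n$:
$$P(\xi)=\prod_g(\xi-v_1\circ g),\qquad
L(\xi)=\sum_g(b\circ g)\prod_{g'\neq g}
\frac{\xi-v_1\circ g'}{v_1\circ g-v_1\circ g'}.$$
Their coefficients lie in $B_n$ and are $G_n$-invariant, so they lie in
$R_0(X)$. We have $P(v_1)=0$ and $L(v_1)=b$. Write
$P(\xi)=\xi^d+\sum_{i<d}\alpha_i\xi^i$, and choose a polynomial $q=q(z)$, with
no zeros on $X$, which is a common denominator for the coefficients of $P$ and
$L$.

Set $v=v_1+\varepsilon/q^2$, where $\varepsilon\neq0$ is small. Then
$$0=q^{2d}P(v_1)=(q^2v-\varepsilon)^d+
\sum_{i<d}q^{2(d-i)}\alpha_i(q^2v-\varepsilon)^i
=(-\varepsilon)^d+q\,H(z,v)$$
for some polynomial $H$. Hence $1/q$ is a polynomial in $z$ and $v$. The same
is therefore true of $v_1$, of the coefficients of $L$, and of $b=L(v_1)$.
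\QED

\noindent{\bf Proof of Theorem \ref{example}.}
Choose a sequence $(b_i)$ in $\bigcup_nB_n$ which is dense in $B$. For
$i,k\in\N$, let $V_{i,k}$ be the set of those $v\in B$ for which some
polynomial in $z$ and $v$ is at distance less than $1/k$ from $b_i$. Each
$V_{i,k}$ is open, and it is dense in $B$ by Lemma \ref{primitive}. By Baire's
theorem there is a function $v$ belonging to all of these sets. Then $z$ and
$v$ generate $B$.

The map $(z,v)$ is thus a homeomorphism of $Y$ onto a compact set
$K\subseteq\C^2$, and it identifies $B$ with $P(K)$. By Lemma \ref{basic}, $K$
is polynomially convex and $P(K)\neq C(K)$. The remaining assertions are Lemmas
\ref{wa} and \ref{peak}.
\QED

\section{Open questions}

The following problems are not settled by our results.
\begin{enumerate}
\item
Is the algebra of Theorem \ref{example} approximately amenable? Either answer
would resolve one of Questions 5.2 and 5.3 of \cite{FH}.
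\item
Can the maximal ideal space of a non-trivial, weakly amenable uniform algebra
be homeomorphic to a plane set?
\end{enumerate}

\sskip
2020 Mathematics Subject Classification: 46J10, 46H25, 30E10, 32E30

\end{document}
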